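\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
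\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\id}{id}

\title{\normalsize\textbf{A smooth tropical curve is realizable if and only if\\ its Lagrangian lift is unobstructed}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a smooth tropical curve in $\RR^n$ or in a tropical torus, and suppose that its standard Lagrangian lift $L_V$ is spin. We prove that $L_V$ is unobstructed for some rank one local system if and only if $V$ is the tropicalization, with multiplicity one, of a curve over the Novikov field. More precisely, the realizations of $V$ are exactly the curves that support branes on $L_V$. This proves a conjecture of Hicks for these lifts, in every genus and ambient dimension. No form of homological mirror symmetry is assumed.

As applications, we show that in genus one unobstructedness is Speyer's well-spacedness condition, and that rigid curves in tropical abelian varieties are realizable in dimension three but not always in dimension four.
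\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that two lifting problems over an integral affine manifold $Q$ have the same answer. A tropical subvariety of $Q$ may be lifted to an analytic subvariety of a non-archimedean space $X_B$, or to an object of the Fukaya category of a symplectic manifold $X_A$. We prove this prediction for smooth tropical curves in a flat base.

Let $\Lambda=\CC((T^\RR))$ be the Novikov field, with valuation ring $\Lambda_0$. Let $\Pi\subset\RR^n$ be zero or a lattice, let $\TT^n=\RR^n/\ZZ^n$, and put
\[
Q=\RR^n/\Pi,\qquad X_A=Q\times \TT^n,\qquad X_B=(\Lambda^*)^n/T^{\Pi}.
\]
The space $X_A$ has symplectic form $\omega=\sum dq_i\wedge d\theta_i$ and Lagrangian fibers $F_q$, $q\in Q$. Coordinatewise valuation gives a map $\trop:X_B\to Q$. A point $z$ over $q$ determines the local system on $F_q$ with holonomy $T^{-q}z$.

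Our tropical subvarieties are finite and pure-dimensional, with all weights equal to one. A connected tropical curve with at least one vertex is \emph{smooth} if each vertex has three edges, with primitive directions $e_1,e_2,-e_1-e_2$ for some basis of $\ZZ^n$.

\subsubsection*{Tropical to $B$ correspondence}
A \emph{realization} of a $k$-dimensional tropical subvariety $V$ is a reduced closed analytic subset $Y\subset X_B$ of pure dimension $k$ with $\trop(Y)=V$ and all tropical multiplicities equal to one. The multiplicity of a $k$-cell is the degree, over its interior, of the projection of $Y$ by $k$ characters that restrict to integral coordinates on the cell. We call $V$ \emph{$B$-realizable} if it has a realization.

Smooth curves in $\RR^n$ are realizable when they have genus zero \cite{NS06} or are not superabundant \cite{CFPU16}. Mikhalkin found a non-realizable curve of genus one \cite[Example 5.12]{Mik04}, and in genus one the answer is Speyer's well-spacedness condition \cite{Spe14,RSW19}. In higher genus there is no comparable criterion.

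\subsubsection*{Tropical to $A$ correspondence}
Every smooth tropical curve has a Lagrangian lift $L_V$, glued from pairs of pants \cite{Mik19,Mat21}. Any obstruction on the $A$-side must therefore be Floer-theoretic. A \emph{brane} on a Lagrangian $L$ is a rank one local system $\rho$ together with a bounding cochain $b$. Its \emph{support} is
\[
\Sigma(L,\rho,b)=\{z\in X_B: HF^*((L,\rho,b),(F_{\trop z},z))\neq0\}.
\]
Hicks \cite{Hic25a} showed that a brane on a lift of $V$ has nonzero Floer cohomology over the generic points of $V$. He deduced that $V$ is realizable, under the assumption that family Floer theory \cite{Abo14} extends to noncompact Lagrangians with bounding cochains. He also proposed the following.

\begin{conjecture}[{\cite[\S1.1]{Hic25a}}]
A geometric Lagrangian lift of a tropical curve $V\subset\RR^n$ is unobstructed if and only if $V$ is $B$-realizable.
\end{conjecture}

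Unobstructedness is known for hypersurfaces \cite{Hic20}, for curves of genus zero \cite{Hic25a,MR20}, and for rigid curves in tropical abelian threefolds \cite{Hic25b}. To our knowledge, no earlier argument turns an arbitrary realization of a curve into a bounding cochain. The recent local-to-global theorem of \cite{AGV26} concerns tautologically unobstructed Lagrangians, and lifts of curves need not be of this kind \cite{Hic25a}.

\subsection{Results}
Standard lifts are defined in Section~\ref{sec:lifts}. On a standard lift, a local system $\rho$ determines a complex line $C_v(\rho)$ at each vertex $v$ (Lemma~\ref{lem:vertex}).

\begin{maintheorem}[Restatement of Theorem~\ref{thm:converse}]\label{A}
Let $V\subset Q$ be a smooth tropical curve, and let $L_V$ be a standard lift which is spin.
\begin{enumerate}
\item The realizations of $V$ are exactly the one-dimensional parts of the supports of branes on $L_V$. In particular, $V$ is $B$-realizable if and only if $L_V$ is unobstructed for some $\rho$.
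\item For a given $\rho$, a bounding cochain exists if and only if $V$ has a realization whose initial degeneration at each vertex $v$ is $C_v(\rho)$.
\end{enumerate}
\end{maintheorem}

The spin condition is part of Hicks's definition of a geometric lift, and it is automatic for $n\le3$. One direction of Theorem~\ref{A} holds for subvarieties of any dimension. It removes the mirror symmetry assumption from the realizability theorem of \cite{Hic25a}, and it adds multiplicities and algebraicity.

\begin{maintheorem}[Restatement of Theorem~\ref{thm:forward}]\label{B}
Let $(\rho,b)$ be a brane on a tame geometric lift $L$ of a $k$-dimensional tropical subvariety $V\subset Q$. Then $\Sigma(L,\rho,b)$ is a closed analytic subset with tropicalization $V$. Its $k$-dimensional part is a realization of $V$, and is algebraic if $Q=\RR^n$.
\end{maintheorem}

The first application confirms the picture proposed in \cite[\S6.4]{Hic25a}.

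\begin{maincorollary}[Restatement of Corollary~\ref{cor:genusone}]
A spin standard lift of a smooth genus one curve in $\RR^n$ is unobstructed for some $\rho$ if and only if the curve is well spaced.
\end{maincorollary}

The second concerns the conjectures of \cite[\S1.3]{Hic25b}, which say that a rigid smooth curve in a tropical abelian variety has an unobstructed lift and is realizable.

\begin{maincorollary}[Restatement of Corollary~\ref{cor:rigid}]
Rigid smooth curves in tropical abelian threefolds are $B$-realizable. There is a rigid smooth curve in a tropical abelian fourfold which is not $B$-realizable, and whose standard lift is spin and obstructed for every $\rho$.
\end{maincorollary}

Multiplicities cannot be dropped from the definition of realizability. If one asks only for $\trop(Y)=V$ as sets, the conjecture is false for rank one branes (Example~\ref{ex:double}).

We note the limits of these results. Theorem~\ref{A} does not treat non-smooth curves, arbitrary lifts of smooth curves, or branes of higher rank. Tameness is the compactness condition under which we define Floer theory. It is automatic for lifts of curves and for compact $Q$, but is a hypothesis otherwise. Finally, we use the de Rham model of Fukaya--Oh--Ohta--Ono, as \cite{Hic25b} does. We do not compare it with the pearly model used in \cite{Hic25a}.

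\subsection{Outline}
Section~\ref{sec:floer} states the Floer theory that we use, and Section~\ref{sec:lifts} describes the lifts. Section~\ref{sec:forward} proves Theorem~\ref{B}. Analyticity of the support is a local property, so no mirror sheaf has to be glued.

Sections~\ref{sec:charts} and~\ref{sec:converse} prove the converse. Even when $b$ is not a bounding cochain, the Floer differential against nearby fibers gives $n-1$ analytic equations on $X_B$. We solve the Maurer--Cartan equation by successive approximation, requiring at the same time that these equations vanish on a given realization $Y$. Near a vertex, the curvature can always be removed to the next order. The equations then cut out a small displacement of $Y$, and a Schwarz lemma shows that this displacement is nearly a translation. A closed one-form cancels the translation. The resulting local corrections glue because they all describe the same curve $Y$. No holomorphic disk is ever counted.

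Section~\ref{sec:applications} contains the applications, and Appendix~\ref{app} two lemmas on analytic curves.

\section{Floer theory with torus fibers}\label{sec:floer}

Let $L\subset X_A$ be a properly embedded, graded, spin Lagrangian, and let $J$ be an $\omega$-tame almost complex structure. We call $L$ \emph{tame} if $(X_A,J,L)$ has bounded geometry and, for each $E$, the nonconstant $J$-holomorphic disks on $L$ of area at most $E$ lie in a compact set.

We use the monotonicity lemma \cite{Sik94} in the following form. Suppose that a connected curve meets a set $Z$ and a point at distance $D$ from $Z$, and that outside $Z$ it is $J$-holomorphic with boundary on $L$. Then
\begin{equation}\label{eq:mono}
\text{energy}\ \ge\ \delta\min(D,D^2),
\end{equation}
where $\delta>0$ depends only on the bounds on the geometry. For tame $L$, the moduli spaces of nonconstant curves below are therefore compact, and the constructions for compact Lagrangians apply.

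A \emph{test torus over $q$} is the image $F$ of $F_q$ under a compactly supported Hamiltonian isotopy, with $F$ transverse to $L$. It comes with a family $J_t$, $t\in[0,1]$, used for strips. This family equals $J$ on the $L$-side of the strip and outside a compact set. We give $F$ the grading and the translation-invariant spin structure of $F_q$. Note that $\pi_2(X_A,F)=0$.

We take the following facts from \cite[\S\S3.7, 4.6, 5.3]{FOOO09}, with the energy estimates of \cite{FOOO13}. For the de Rham model see \cite{Fuk10,FOOO20,Fuk17}.

\begin{description}
\item[(F1)] For a rank one complex local system $\rho$ on $L$ there is a gapped filtered $A_\infty$ algebra $A=\Omega^*(L;\CC)\widehat\otimes\Lambda_0$. Its operations $\fm_k$ are $d$ and $\wedge$, up to sign, plus contributions of nonconstant disks $u$ weighted by $T^{\omega(u)}\rho(\partial u)$. For $b\in A^1$ with $\val b>0$, the curvature $\fm_0^b=\sum_k\fm_k(b,\dots,b)$ satisfies $\fm_1^b(\fm_0^b)=0$. We call $b$ a bounding cochain if $\fm_0^b=0$.

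\item[(F2)] For a test torus $F$ over $q$ and $z\in\trop^{-1}(q)$, the $\Lambda$-span $M(F)_z$ of $L\cap F$ is a filtered $A_\infty$ module over $A$, with operations $\fn_k(x;a_1,\dots,a_k)$. A strip $u$ has weight
\begin{equation}\label{eq:weight}
\pm T^{\omega(u)}\rho(\partial_Lu)\,(T^{-q}z)^{a(u)},
\end{equation}
where $a(u)\in H_1(F)=\ZZ^n$ is its $F$-boundary, closed up by fixed paths. Put $\partial_b=\sum_k\fn_k(\,\cdot\,;b,\dots,b)$, and let $\fn^b(\,\cdot\,;a)$ be the derivative of $\partial_b$ with respect to $b$ in the direction $a$. Then
\begin{equation}\label{eq:square}
\partial_b^2=\pm\fn^b(\,\cdot\,;\fm_0^b).
\end{equation}

\item[(F3)] For test tori $F,F'$ over $q$, continuation strips define $A$-module homomorphisms $\psi:M(F)_z\to M(F')_z$ and $\psi':M(F')_z\to M(F)_z$, and a homotopy $H$ from $\psi'\psi$ to the identity. They lower valuations by an amount bounded in terms of the Hofer length of the isotopy. In the notation of (F2),
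\begin{align}
\partial_b\psi_b-\psi_b\partial_b&=\pm\psi^b(\,\cdot\,;\fm_0^b),\label{eq:chain}\\
\psi'_b\psi_b-\id&=\partial_bH_b+H_b\partial_b\pm H^b(\,\cdot\,;\fm_0^b).\label{eq:homotopy}
\end{align}
A path of almost complex structures induces a pseudo-isotopy of $A$ and of its modules. Hence changes of $J$ and Hamiltonian isotopies of $L$ carry branes to branes and preserve supports.

\item[(F4)] Below any energy level fixed in advance, the operations with at most one input from $A$ are integrals over arbitrarily small perturbations of the moduli spaces. Moduli spaces that are regular and free of bubbles need not be perturbed.
\end{description}

The next lemma is Fukaya's trick \cite[\S13]{Fuk10}. We arrange it so that the algebra $A$ does not change.

\begin{lemma}\label{lem:trick}
Let $F$ be a test torus over $q$. There are constants $r,K>0$, depending only on the geometry near $F$, such that \eqref{eq:weight} defines an $A$-module $M(F)_z$ whenever $|\trop z-q|\le r$. The weight of $u$ has valuation at least $\frac12\omega(u)-K$, and the coefficients of $\partial_b$ are analytic in $z$. Property {\rm(F3)} holds between $M(F)_z$ and the module of any test torus over $\trop z$, with an additional loss of valuation bounded by a multiple of $K$.
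\end{lemma}

\begin{proof}
Put $\nu=\trop z-q$. Choose a closed one-form on $F$ that represents $\nu$, depends linearly on $\nu$, and vanishes near the finite set $L\cap F$. Its graph $F''$ in a Weinstein neighborhood is Hamiltonian isotopic to $F_{q+\nu}$. For small $\nu$ there is a $C^1$-small isotopy $\phi_s$, supported near $F$ and equal to the identity near $L$, with $\phi_1(F)=F''$. The structures $(\phi_s)_*J_t$ are tame, and $\omega(\phi_1\circ u)\ge\frac12\omega(u)$ for holomorphic $u$.

Composition with $\phi_1$ identifies the moduli spaces for $(L,F,J_t)$ with those for $(L,F'',(\phi_1)_*J_t)$. We use it to transport Kuranishi structures and perturbations. On disks it preserves areas and boundary values, so it leaves $A$ unchanged. On strips it adds $\langle\nu,a(u)\rangle$ to the area, up to bounded terms that depend only on the endpoints. After a bounded rescaling of generators, $M(F)_z$ is thus the module of $(F'',(\phi_1)_*J_t)$ at $z$. This gives the estimate and the convergence.

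Now return to $J_t$ along the path $(\phi_s)_*J_t$, keeping $F''$ fixed. The disks for $(\phi_s)_*J$ are the $\phi_s$-images of the $J$-disks. So each parametrized moduli space of disks is a product with $[0,1]$, and its evaluation maps do not depend on $s$. With product perturbations the pseudo-isotopy of $A$ is constant, and the induced equivalence is one of $A$-modules. Finally apply (F3) to $F''$.
\end{proof}

\section{Geometric lifts}\label{sec:lifts}

The following is the definition of \cite[\S3]{Hic25a}, except that tameness replaces admissibility and we allow translations in the fibers.

\begin{definition}
A \emph{tame geometric lift} of $V$ is a tame Lagrangian $L$ that is Hamiltonian isotopic, for every $\eps>0$, to a Lagrangian lying over the $\eps$-neighborhood of $V$. Away from the $\eps$-neighborhood of the codimension one skeleton, this Lagrangian must agree over each cell with a fiberwise translate of the periodized conormal bundle.
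\end{definition}

By cutting off Hamiltonians, these properties can be achieved over any compact subset of $Q$ with a compactly supported isotopy.

\begin{example}[The flat model, cf.\ {\cite[\S2.4]{Hic25a}}]\label{ex:flat}
Let $L=\{q_j=0\text{ for }j>k,\ \theta_j=\text{const for }j\le k\}$, with the product complex structure. For $q$ in the base of $L$ and small $\kappa>0$, the \emph{flat test torus} is the graph of $\kappa\,d\sum_{j>k}\cos2\pi\theta_j$ over $F_q$. Its intersection points with $L$ form the monomial basis of an exterior algebra on $x_{k+1},\dots,x_n$. All strips are regular, and the rigid ones are two bigons of area $2\kappa$ in each direction. After rescaling generators by units,
\begin{equation}\label{eq:koszul}
\fn_0=T^{2\kappa}\sum_{j>k}\pm(z_j-\sigma_j)\,x_j\wedge(\,\cdot\,).
\end{equation}
Here $\sigma_j\in\CC^*$ is the holonomy of $\rho$ around the $j$th circle, times a sign fixed by the spin structure. We choose the holonomy convention on $F_q$ accordingly.
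\end{example}

We call the union of the rays spanned by $e_1,e_2,-e_1-e_2$ the \emph{tripod}.

\begin{definition}
A \emph{model pair of pants} is a graded, embedded Lagrangian pair of pants $P\subset\RR^2\times\TT^2$ with the following properties.
\begin{description}
\item[(P1)] Outside a compact set, $P$ consists of the half-cylinders $\{(te,\theta):\langle\theta,e\rangle=\theta_0\}$ over the three rays $e$ of the tripod, for a common $\theta_0\in\{0,\frac12\}$.
\item[(P2)] The form $q\cdot d\theta$ has a compactly supported primitive on $P$.
\item[(P3)] Over each point of the tripod, some test torus meets $P$ in exactly two points, of degrees $0$ and $1$. Far from the origin the flat test torus does so.
\end{description}
\end{definition}

The usual local model \cite{Mik19}, \cite[\S2.5]{Hic25a} has these properties. Let $P_0$ be the hyperk\"ahler rotation of the complex line $1+z_1+z_2=0$. Each end of $P_0$ is the graph of an exponentially small exact form over a cylinder as in (P1), with $\theta_0=\frac12$. Cut off the primitives far out, respecting the symmetry of order three. This gives (P1), and the symmetry gives (P2).

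The tripod lies in the interior of the amoeba of the line, so $F_q$ meets $P_0$ transversally in two points of opposite sign. Where the ends are $C^2$-small compared with $\kappa$, the flat test torus does the same for $P$. The phases of $P$ and of these tori are nearly constant and differ by nearly $\frac12$. Hence only two consecutive degrees can occur, which gives (P3). Sliding the three ends slowly and symmetrically gives a model with $\theta_0=0$.

Now let $V$ be a smooth curve. At a vertex $v$, take integral coordinates centered at $v$ in which $V$ is the tripod. The \emph{vertex model} $L^v\subset\RR^n\times\TT^n$ is the product of $P$ with the zero section of $T^*\TT^{n-2}$. For an edge with primitive direction $e$, the \emph{edge model} $L^e$ is the flat Lagrangian $\{\langle\theta,e\rangle=\theta_0\}$ over the line through the edge. Both models are exact.

\begin{definition}
The \emph{standard lift} $L_V=L_V^\eps$, for small $\eps$, is obtained by dilating each $L^v$ by $\eps$ in the $q$-directions and gluing along the $L^e$.
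\end{definition}

The gradings agree along the edges by (P3). The Lagrangians $L_V^\eps$ are Hamiltonian isotopic by (P2). By \eqref{eq:mono}, a disk of bounded area that is far out has its boundary on a single exact end, so it is constant. Hence a spin standard lift is a tame geometric lift.

\section{Unobstructedness implies realizability}\label{sec:forward}

\begin{theorem}\label{thm:forward}
Let $(\rho,b)$ be a brane on a tame geometric lift $L$ of a $k$-dimensional tropical subvariety $V$. Then $\Sigma=\Sigma(L,\rho,b)$ is closed analytic and $\trop\Sigma=V$. The union $Y$ of its $k$-dimensional components is a realization of $V$, and is algebraic if $Q=\RR^n$. Over the interior of a $k$-cell, the initial degeneration of $Y$ is the coset $\{z_j=\sigma_j\}$ of Example~\ref{ex:flat}.
\end{theorem}

Step 1 below follows the tautologically unobstructed case in \cite[Proposition 5.9]{SS21}. Step 2 sharpens the leading order computation of \cite[\S5]{Hic25a}.

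\begin{proof}
\emph{Step 1: analyticity.}
By Lemma~\ref{lem:trick}, over a neighborhood of any $q$ the set $\Sigma$ is the locus where a finite complex of matrices of analytic functions fails to be exact. So $\Sigma$ is closed analytic. If $q\notin V$, a Hamiltonian isotopy separates $L$ from $F_q$. Hence $\trop\Sigma\subset V$. The tropicalization of a $d$-dimensional analytic set is a locally finite union of polytopes, of dimension $d$ \cite[\S5]{Gub07}. Thus $\dim\Sigma\le k$, and $\trop Y$ is closed.

\emph{Step 2: the interior of a cell.}
Let $q$ be interior to a $k$-cell. By (F3) we may assume that $L$ and $J$ agree with the flat model over a ball around $q$. By \eqref{eq:mono}, curves that meet the flat test torus and leave this region have area at least some $E>0$ independent of $\kappa$. Choose $2\kappa<\min(E,\val b)$. Over the affinoid $\trop^{-1}(q)$, the differential $T^{-2\kappa}\partial_b$ then has coefficients of nonnegative valuation. Modulo a positive power of $T$ it is the Koszul differential of the functions $z_j-\sigma_j$.

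The Koszul complex is exact except in top degree, and by $T$-adic completeness so is $\partial_b$. Its top cohomology is the quotient of the ring of $\trop^{-1}(q)$ by $n-k$ functions with reductions $z_j-\sigma_j$. Therefore $\Sigma\cap\trop^{-1}(q)$ is the common zero set of these functions. By Hensel's lemma it is a graph over the affinoid torus with coordinates $z_1,\dots,z_k$.

So over the interior of each cell, $\Sigma$ has pure dimension $k$, multiplicity one, and the stated initial degeneration. Since $\trop Y$ is closed, it equals $V$.

\emph{Step 3: algebraicity.}
Let $Q=\RR^n$. Choose integral coordinates in which projection to the first $k$ coordinates is injective on every cell. Then $|q|\le K(1+|q_1|+\dots+|q_k|)$ on $V$ for some $K$. Hence $Y\to(\Lambda^*)^k$ is proper with affinoid preimages of polytopal domains, and so is finite.

The characteristic polynomial of each $z_j$ for this map has coefficients analytic on $(\Lambda^*)^k$. Their valuations are bounded below by $-K'(1+|q_1|+\dots+|q_k|)$, so they are Laurent polynomials. Thus $Y$ lies in an algebraic set of dimension $k$, and is a union of its analytic irreducible components. These components are algebraic \cite[\S2.3]{Con99}.
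\end{proof}

\section{Local equations for a standard lift}\label{sec:charts}

Fix a spin standard lift and a local system $\rho$. Put $R=1/\eps$, dilate $Q$ by $R$, and replace $T$ by $T^R$. This identifies the Floer theory of $L_V^\eps$ with that of a Lagrangian $L$ having copies of the undilated $L^v$ at the vertices. From now on $V$ denotes the dilated curve, whose bounded edges have lengths proportional to $R$.

\medskip\noindent\textbf{Convention.} The letter $K$ denotes constants that do not depend on $R$, on the chart, or on the cochains and valuations considered. We write $\alpha=O(T^\mu)$ for $\val\alpha\ge\mu-K$. The valuation of a form refers only to its exponents of $T$, so $d$ and cut-off functions do not lower it.
\medskip

Choose $J$ independently of $R$ near the vertices, and constant away from a fixed neighborhood of $V$. Along each edge, let it be translation invariant and equal to the product structure of Example~\ref{ex:flat} on a tube. The bounds on the geometry are then uniform in $R$. Over any ball whose radius is a sufficiently small multiple of $R$, the pair $(L,J)$ is part of one of finitely many vertex models.

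\subsection{Charts}
A \emph{chart} is a closed segment or small tripod $I\subset V$, together with a test torus $F$ over a point of $I$. We require that $I$ lie in the open ball of radius $r$ given by Lemma~\ref{lem:trick}. We also require that $M(F)$ have one generator $x$ of degree $0$, exactly $n-1$ generators of degree $1$, and none of negative degree. By (P3) and Example~\ref{ex:flat}, such tori exist over every point. The \emph{equations} of the chart are
\[
f_I^b=\partial_bx:\ \trop^{-1}(I)\longrightarrow\Lambda^{n-1}.
\]
We write $f_I^v,\fn_k^v$ and $f_I^e,\fn_k^e$ for the same objects in the models $L^v$ and $L^e$, with $b=0$.

We subdivide $V$ into charts that meet only at endpoints, all interior to edges. Up to a fixed distance $d_1$ from each vertex we use a finite collection independent of $R$. The distance $d_1$ is chosen in Lemma~\ref{lem:vertex}. Further out we use flat test tori over short segments.

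In each chart we take $J_t=J$ outside a ball of radius $K$, and choose $J_t$ generically so that strips are regular in the models containing the chart. In flat charts $J_t$ is a small perturbation of $J$, so \eqref{eq:koszul} still holds. With these choices, the isotopies comparing adjacent charts have support of diameter at most $K$ and Hofer length at most $K$.

\begin{lemma}\label{lem:transfer}
There is a constant $K$ with the following property. Let $z$ lie over the common endpoint of charts $I$ and $I'$, and let $\psi$ be the comparison map at $z$. Suppose that $\val\fm_0^b\ge K$, and that $f_I^b(z)$ and $\psi^b(x;\fm_0^b)$ have valuation at least $\mu\ge K$. Then $\val f_{I'}^b(z)\ge\mu-K$. The same holds in the models.
\end{lemma}

\begin{proof}
For degree reasons, $\psi_bx=ux'$ and $\psi'_bx'=u'x$ for scalars $u,u'$, and $H_bx=0$. By \eqref{eq:homotopy},
\[
(uu'-1)x=H_bf_I^b(z)\pm H^b(x;\fm_0^b),
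\]
which has positive valuation if $K$ is large. Since $\val u'$ is bounded below, $\val u$ is bounded above. Now \eqref{eq:chain} gives $u\,f_{I'}^b(z)=\psi_bf_I^b(z)\pm\psi^b(x;\fm_0^b)$.
\end{proof}

\subsection{The edge and vertex models}
For $\xi\in\Lambda^n$, let $Df(z)[\xi]$ be the derivative of $f(ze^{s\xi})$ at $s=0$. If $\val f\ge\mu$ over $I$ and $\val\xi>0$, expansion in Laurent series gives
\begin{equation}\label{eq:taylor}
\val Df(z)[\xi]\ge\mu+\val\xi,\qquad
\val\bigl(f(ze^\xi)-f(z)-Df(z)[\xi]\bigr)\ge\mu+2\val\xi.
\end{equation}

In either model, a rigid strip $u$ contributes to $\fn_1(x';\eta)$, for a one-form $\eta$, its weight times $\pm\int_{\partial_Lu}\eta$. If $\eta=dg$, this integral depends only on the endpoints of $u$. If $\eta=t\cdot d\theta$, which is closed on $X_A$, Stokes' theorem shows that it equals $\pm\langle t,a(u)\rangle$ plus a term depending only on the endpoints. Hence
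\begin{equation}\label{eq:divisor}
\fn_1(x';\eta_t+dg)(p)=\pm D(\fn_0x')(p)[t]\qquad\text{whenever }(\fn_0x')(p)=0.
\end{equation}
Here $\eta_t=\pm t\cdot d\theta$, and we fix its sign so that \eqref{eq:divisor} has a plus sign in degree zero.

Let $C_e(\rho)$ be the coset $\{z_j=\sigma_j\}$ attached to $L^e$ by Example~\ref{ex:flat}. It determines the restriction of $\rho$ to $L^e$.

\begin{lemma}\label{lem:edge}
Let $p\in C_e(\rho)$ lie over a flat chart. Then $\fn_0^e(p)=0$. For a closed form $\eta$ on $L^e$ of degree $1$ or $2$, with coefficients in $\Lambda$, the valuations of $\fn_1^e(x;\eta)(p)$ and of the class $[\eta]$ differ by at most $K$.
\end{lemma}

\begin{proof}
The differential vanishes at $p$ by \eqref{eq:koszul}. So $\fn_1^e$ makes $M(F)_p$ a module over the exterior algebra $H^*(L^e;\Lambda)$. By \eqref{eq:koszul} and \eqref{eq:divisor}, the class $[d\theta_j]$ acts on the monomial basis as $T^{2\kappa}x_j\wedge(\,\cdot\,)$, up to units. The claim follows.
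\end{proof}

A \emph{line at $v$} is a translate by $(\CC^*)^n$ of
\[
\{1+z_1+z_2=0,\ z_3=\dots=z_n=1\}\subset(\Lambda^*)^n,
\]
in the coordinates centered at $v$. Along each leg it is asymptotic to a coset, from which it differs by $O(T^d)$ at lattice distance $d$. A line is determined by its three asymptotes. Its normal bundle $N$ is a quotient of the bundle $\cO^n$ of invariant vector fields, and we give $N$ the quotient valuation. For a line $C$, we write $C_I=C\cap\trop^{-1}(I)$.

\begin{lemma}\label{lem:vertex}
There is a line $C=C_v(\rho)$ with asymptotes $C_e(\rho)$. This defines a bijection from rank one complex local systems on $L^v$ to lines at $v$. For every chart $I$ of $L^v$ and every $p\in C_I$, we have $f_I^v(p)=0$, and
\[
Df_I^v(p):N_p\longrightarrow\Lambda^{n-1}
\]
is an isomorphism that changes valuations by at most $K$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:forward} to $L^v$ with $b=0$. The one-dimensional part $C$ of the support is an algebraic realization of the tripod. Its closure in $\PP^2\times(\Lambda^*)^{n-2}$ is proper and has degree one, so $C$ is a line with coefficients in $\Lambda$. Zeros of $f_I^v$ lie in the support, because at such a point $x$ is a nonzero class in $HF^0$.

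For a flat chart at distance $d$ from $v$, \eqref{eq:mono} gives $f_I^v=f_I^e+O(T^{\delta'd})$ for a fixed $\delta'>0$. Choose $d_1$ so that this error has valuation greater than $2\kappa$ for $d\ge d_1$. By Hensel's lemma, the zero set of $f_I^v$ is then an annulus close to $C_e(\rho)$, which must be $C_I$. The derivative on $N$ shifts valuations by exactly $2\kappa$. Letting $d\to\infty$ shows that the asymptotes of $C$ are the $C_e(\rho)$. In particular, $C$ has complex coefficients.

We treat the finitely many remaining charts by induction towards $v$. Suppose the claim holds for a chart adjacent to $I$. Apply Lemma~\ref{lem:transfer} in both directions, with zero curvature. At points of $C$ over the common endpoint, it shows that $f_I^v$ vanishes, and that it does not vanish to second order in any normal direction. As $C_I$ is irreducible, $f_I^v$ vanishes on $C_I$.

Near $\trop^{-1}(I)$, the zero scheme of $f_I^v$ is cut out by $n-1$ equations and lies in the one-dimensional support. It is therefore a local complete intersection supported on $C$, and so is Cohen--Macaulay. It is reduced at one point of $C_I$, hence along all of $C_I$. Thus $Df_I^v$ is invertible on $N|_{C_I}$. The maximum principle on the affinoid $C_I$ bounds it and its inverse.

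Finally, $H_1(L^v)=H_1(\TT^n)$. Twisting $\rho$ by a character translates the cosets $C_e(\rho)$, and hence $C_v(\rho)$, by the corresponding element of $(\CC^*)^n$. This group acts simply transitively on both sets.
\end{proof}

\subsection{Locality}
For $0<s<1$, let $S_v(s)\subset V$ be the star of $v$ with each bounded edge cut at the fraction $s$ of its length. Unbounded edges are kept whole. Let $U_v(s)\subset L$ be the corresponding open piece, which is diffeomorphic to $L^v$.

For each edge $e$, fix a chart $I_e$ containing the midpoint of $e$. If $e$ is unbounded, use the point at distance $R$ from its vertex instead. We regard forms on pieces of $L$ as forms on the models by extending them. A closed form extends to a closed form after the piece is shrunk slightly.

\begin{lemma}\label{lem:local}
Let $\gamma=\gamma_0R$, with $\gamma_0>0$ sufficiently small. For large $R$ the following hold.
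\begin{enumerate}
\item Every nonconstant disk on $L$ has area at least $3\gamma$.
\item Over a chart $I\subset S_v(0.7)$, the operations $\fn_0,\fn_1$ agree with $\fn_0^v,\fn_1^v$ modulo $T^{3\gamma}$. Modulo $T^{\val a+3\gamma}$, both $\fn_1(x;a)$ and $\psi_1(x;a)$ depend only on the restriction of $a$ to $U_v(0.8)$. Here $\psi$ is the comparison map to an adjacent chart.
\item Over $I_e$, the operations $\fn_0,\fn_1$ agree with $\fn_0^e,\fn_1^e$ modulo $T^{3\gamma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a sufficiently small multiple of $R$ as a radius. A disk lying over a ball of this radius lies in an exact model, so it is constant. Any other disk has area at least a fixed multiple of $R$, by \eqref{eq:mono}. This proves (1).

The strips and continuation strips of a chart are $J$-holomorphic outside a ball of radius $K$. By \eqref{eq:mono}, (F3) and Lemma~\ref{lem:trick}, those that leave the large ball contribute with valuation at least $3\gamma$. This holds both in $L$ and in the model. The remaining curves are the same in $L$ and in the model, and have their $L$-boundary in $U_v(0.8)$. The strips among them are regular and free of bubbles. Now apply (F4).
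\end{proof}

\section{Realizability implies unobstructedness}\label{sec:converse}

Let $Y$ be a realization of $V$. By Lemma~\ref{lem:shape}, its initial degenerations are lines $C_v$ whose asymptotes match along bounded edges. By Lemma~\ref{lem:vertex}, these lines come from local systems on the $L^v$ that are isomorphic on the overlaps. These glue, so there is a local system $\rho$ on $L$ with $C_v(\rho)=C_v$ for all $v$. Fix any such $\rho$.

Lemma~\ref{lem:shape} also gives parametrizations $y_v$ of $Y$ by $C_v$ over $S_v(0.7)$. Dilation multiplies all valuations by $R$. After decreasing $\gamma_0$, we may therefore assume that
\begin{equation}\label{eq:close}
\val\bigl(y_v(p)/p-1\bigr)\ge3\gamma,
\end{equation}
and that each point of $Y$ over $I_e$ is within $T^{3\gamma}$ of a point of $C_e(\rho)$. We also assume that every bounded edge has lattice length at least $20\gamma$.

We say that $b\in A^1$ has \emph{precision $\lambda$} if $\val b\ge\gamma$ and
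\[
\val\fm_0^b\ge\lambda,\qquad \val f_I^b(y)\ge\lambda\quad\text{for all charts $I$ and all $y\in Y$ over $I$}.
\]

\begin{prop}\label{prop:step}
Let $R$ be large. If $b$ has precision $\lambda\ge2\gamma$, then there is $h\in A^1$ with $h=O(T^\lambda)$ such that $b+h$ has precision $\lambda+\gamma-K$.
\end{prop}

\begin{proof}
We write $\equiv$ for equality up to $O(T^{\lambda+\gamma})$.

Let $b'$ be any cochain with $\val b'\ge\gamma$, and let $h=O(T^\lambda)$. For large $R$ we have $\val h\ge\gamma$. Apart from $dh$ and $\fn_1(x;h)$, every term involving $h$ in the expansions of $\fm_0^{b'+h}$ and $f_I^{b'+h}$ contains a further factor $b'$, a further factor $h$, or a nonconstant disk. So
\begin{equation}\label{eq:linear}
\fm_0^{b'+h}\equiv\fm_0^{b'}+dh,\qquad f_I^{b'+h}\equiv f_I^{b'}+\fn_1(x;h),
\end{equation}
where we absorb the sign of $d$ into the notation. In the same way, $\fm_1^b(\fm_0^b)=0$ gives $d\fm_0^b\equiv0$.

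Let $I\subset S_v(0.7)$ and $y=y_v(p)$ with $p\in C_I$. By Lemma~\ref{lem:local}, $f_I^{b'}=f_I^v+O(T^\gamma)$. Suppose that $\xi$, $t$ and $g$ are $O(T^\lambda)$, and that $a=O(T^\lambda)$ satisfies $a\equiv\eta_t+dg$ on $U_v(0.8)$. Then \eqref{eq:taylor}, \eqref{eq:divisor} and \eqref{eq:close} give
\begin{align}
f_I^{b'}(ye^{-\xi})&\equiv f_I^{b'}(y)-Df_I^v(p)[\xi],\label{eq:move}\\
\fn_1(x;a)(y)&\equiv Df_I^v(p)[t].\label{eq:translate}
\end{align}

\emph{Step 1: the curvature is exact near each vertex.}
Since $d\fm_0^b\equiv0$, truncating the series in $T$ gives a closed two-form $o\equiv\fm_0^b$ with $\val o\ge\lambda$. Let $y\in Y$ lie over $I_e$. The flat differential vanishes on $C_e(\rho)$, so $\partial_b=O(T^\gamma)$ at $y$. Also $\partial_bx=f_I^b(y)=O(T^\lambda)$ for $I=I_e$. By \eqref{eq:square},
\[
\fn_1(x;o)(y)\equiv\pm\partial_b^2x\equiv0.
\]
Lemmas~\ref{lem:local}(3) and~\ref{lem:edge} now show that the class of $o$ in $H^2(L^e;\Lambda)$ is $\equiv0$.

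By the K\"unneth formula,
\[
H^2(L^v)=\bigl(H^1(P)\otimes H^1(\TT^{n-2})\bigr)\oplus H^2(\TT^{n-2}),
\]
and this group injects into the sum of the groups $H^2(L^e)$ over the three legs. Taking primitives coefficient by coefficient, we find a one-form $h_v=O(T^\lambda)$ on $U_v(0.9)$ with $\fm_0^b+dh_v\equiv0$ there.

Let $\chi_v$ be a cut-off function supported in $U_v(0.9)$ and equal to $1$ on $U_v(0.8)$. Put $b_v=b+\chi_vh_v$. By \eqref{eq:linear}, the curvature of $b_v$ is $O(T^\lambda)$ everywhere and $\equiv0$ on $U_v(0.8)$. Moreover, $f_I^{b_v}=O(T^\lambda)$ on $Y$.

\emph{Step 2: the error is a normal vector field.}
For $I\subset S_v(0.7)$, define an analytic section of $N$ over $C_I$ by
\[
s_I(p)=Df_I^v(p)^{-1}\,f_I^{b_v}(y_v(p)).
\]
By Lemma~\ref{lem:vertex}, $s_I=O(T^\lambda)$. We claim that $s_I\equiv s_{I'}$ over the common endpoint of two such charts.

Let $p$ lie over that endpoint. Lift $s_I(p)$ to $\xi\in\Lambda^n$ of the same valuation, and put $z=y_v(p)e^{-\xi}$. Then $f_I^{b_v}(z)\equiv0$ by \eqref{eq:move}. We also have $\psi^{b_v}(x;\fm_0^{b_v})\equiv0$. Indeed, the terms containing $b_v$ gain $\gamma$, and the term $\psi_1$ sees only $U_v(0.8)$ by Lemma~\ref{lem:local}(2). Lemma~\ref{lem:transfer} therefore gives $f_{I'}^{b_v}(z)\equiv0$. Applying \eqref{eq:move} to $I'$, we obtain $s_{I'}(p)\equiv[\xi]=s_I(p)$.

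\emph{Step 3: cancelling the error.}
By Lemma~\ref{lem:schwarz}, there is $t_v\in\Lambda^n$ with $t_v=O(T^\lambda)$ and $s_I\equiv[t_v]$ for all $I\subset S_v(0.6)$. Replace $h_v$ by $h_v-\eta_{t_v}$. This does not change $dh_v$. By \eqref{eq:linear} and \eqref{eq:translate}, we now have
\begin{equation}\label{eq:localsolution}
f_I^b(y)+\fn_1(x;\chi_vh_v)(y)\equiv0\qquad\text{for $I\subset S_v(0.6)$ and $y\in Y$ over $I$}.
\end{equation}

\emph{Step 4: gluing.}
Let $e$ be a bounded edge from $v$ to $w$. On the part of $U_v(0.8)\cap U_w(0.8)$ over $e$, we have $d(h_v-h_w)\equiv0$. The chart $I_e$ lies in both $S_v(0.6)$ and $S_w(0.6)$. Subtracting the two instances of \eqref{eq:localsolution} gives
\[
\fn_1(x;\chi_vh_v-\chi_wh_w)(y)\equiv0\qquad\text{for $y\in Y$ over $I_e$}.
\]
After truncating $h_v-h_w$ to a closed form, Lemmas~\ref{lem:local}(3) and~\ref{lem:edge} show that its class in $H^1(L^e;\Lambda)$ is $\equiv0$. So $h_v-h_w\equiv dg_e$ on this overlap, for some function $g_e=O(T^\lambda)$.

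Let $\chi$ be a function on $e$ that passes from $0$ on the side of $v$ to $1$ on the side of $w$, within the middle tenth of the edge. Define $h$ to be $h_v$ near each vertex $v$ and along its unbounded edges, and over $e$ put
\[
h=(1-\chi)h_v+\chi h_w-g_e\,d\chi.
\]
On the overlap, $h\equiv h_v-d(\chi g_e)$ and $h\equiv h_w+d((1-\chi)g_e)$. Hence on each $U_v(0.8)$ we have $h\equiv h_v+dg$ for a function $g=O(T^\lambda)$.

By \eqref{eq:linear}, $\fm_0^{b+h}\equiv0$ on all of $L$. Every chart lies in some $S_v(0.6)$. So \eqref{eq:localsolution}, together with \eqref{eq:translate} for $t=0$, gives $f_I^{b+h}\equiv0$ on $Y$ for all $I$. Finally, $\val(b+h)\ge\gamma$.
\end{proof}

\begin{theorem}\label{thm:converse}
Let $L_V$ be a spin standard lift of a smooth curve $V$. For every realization $Y$ of $V$ there is a local system $\rho$ such that the $C_v(\rho)$ are the initial degenerations of $Y$. For every such $\rho$ there is a bounding cochain $b$ such that $Y$ is the one-dimensional part of $\Sigma(L_V,\rho,b)$. Conversely, every brane $(\rho,b)$ arises in this way from a realization.
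\end{theorem}

\begin{proof}
We constructed $\rho$ above. By Lemmas~\ref{lem:vertex} and~\ref{lem:local} and \eqref{eq:close}, the cochain $b=0$ has precision $2\gamma$ when $R$ is large. Fix $R$ so large that also $\gamma-K\ge1$ in Proposition~\ref{prop:step}.

Iterating the proposition gives corrections whose valuations tend to infinity. Their sum $b$ satisfies $\val b\ge\gamma$ and $\fm_0^b=0$. Moreover, $f_I^b$ vanishes on $Y$ for every $I$. So $x$ is a nonzero class in $HF^0$ at each point of $Y$, and $Y\subset\Sigma(L,\rho,b)$.

By Theorem~\ref{thm:forward}, the one-dimensional part of $\Sigma(L,\rho,b)$ has multiplicity one along $V$. It therefore has no components besides those of $Y$. Undoing the dilation gives a brane on $L_V^\eps$ for one small $\eps$. Hamiltonian invariance gives it for the others.

Conversely, the one-dimensional part of the support of a brane is a realization by Theorem~\ref{thm:forward}. Its initial degeneration at $v$ is a line with asymptotes $C_e(\rho)$, so it is $C_v(\rho)$.
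\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Speyer's well-spacedness criterion}
Consider a trivalent parametrized tropical curve of genus one in $\RR^n$. It is \emph{well spaced} if the following holds for every hyperplane that contains its circuit but not the whole curve: the minimal distance from the circuit to a point where the curve leaves the hyperplane is attained at least twice. Such a curve is the tropicalization of a curve of genus one if and only if it is well spaced \cite{Spe14,RSW19}. By Lemma~\ref{lem:shape}, a realization of a smooth curve $V$ has skeleton $V$ and the same genus. Theorem~\ref{thm:converse} therefore gives the following.

\begin{corollary}\label{cor:genusone}
A spin standard lift of a smooth genus one curve $V\subset\RR^n$ is unobstructed for some $\rho$ if and only if $V$ is well spaced.
\end{corollary}

\begin{example}\label{ex:double}
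Let $V\subset\RR^3$ be a smooth genus one curve with rational vertices that is not well spaced. Then $L_V$ is obstructed for every $\rho$. The connected double cover of $V$ is a parametrized curve of genus one, and it is well spaced because the deck transformation pairs up the relevant distances. By Speyer's theorem there is an algebraic curve whose tropicalization is $V$ as a set. Its multiplicities are two.
\end{example}

\subsection{Rigid curves in abelian varieties}
A curve in $Q$ is \emph{rigid} if its only deformations in $Q$ are translations.

\begin{corollary}\label{cor:rigid}
Every rigid smooth curve in a tropical abelian threefold is $B$-realizable. There is a rigid smooth curve in a tropical abelian fourfold that is not $B$-realizable, and whose standard lift is spin and obstructed for every $\rho$.
\end{corollary}

\begin{proof}
In dimension three, the lift of a rigid smooth curve is unobstructed in the de Rham model \cite[Theorem B]{Hic25b}. Theorem~\ref{thm:forward} then gives a realization.

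For dimension four, let $G$ be the edge graph of a triangular prism. It consists of triangles $\Delta_1,\Delta_2$ joined by three rungs, to which we give distinct lengths $\ell_1,\ell_2,\ell_3$. Let $Q$ be the Jacobian of $G$, and let $V$ be the Abel--Jacobi image. The character lattice is $H_1(G;\ZZ)$, and the direction of an edge is the functional that reads off its coefficient in a cycle.

Since $G$ has no bridges, $V$ is embedded \cite{BF11}. It is smooth, because removing two edges at a vertex leaves $G$ connected. It is rigid, because the length of each edge is, up to sign, the period pairing of the two faces containing it.

\emph{The lift is spin.}
Relative to the invariant spin structure, a spin structure on $L^e$ is a character $\sigma_e:e^\perp\to\{\pm1\}$. A spin pair of pants has an odd number of bounding boundary circles. So three such characters extend over $L^v$ exactly when they agree on $H_1(\TT^{n-2})$ and $\prod\sigma_{e_i}(m_i)=-1$. Here the $m_i\in e_i^\perp$ are lifts of the boundary circles with $\sum m_i=0$.

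Modulo $2$, the group $e^\perp$ has as a basis the three faces not containing $e$. Let $\sigma_e=-1$ on each of them. Consider a vertex with faces $B_1,B_2,B_3$, and let $B_4,B_5$ be the other faces. The three characters agree on $B_4$ and $B_5$. We may take $m_1=B_1$, $m_2=B_2$ and $m_3=B_3+B_4+B_5$, and the product is $-1$. So the spin structures glue.

\emph{The curve is not realizable.}
We use a residue form of Speyer's obstruction. Suppose that $Y$ is a realization, and let $W$ be the part of its normalization over $\Delta_2$ and the open rungs. The period pairing of $\Delta_1$ and $\Delta_2$ vanishes, so $z^{\Delta_1}$ is single-valued on $W$. By Lemma~\ref{lem:shape} its valuation and reduction are constant there. After dividing it by a constant, $g=\log z^{\Delta_1}$ is an analytic function on $W$ of positive valuation.

Over the $i$th rung, choose a coordinate $w$ whose valuation is the distance from $\Delta_2$. Write
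\[
g=\sum a_kw^k,\qquad d\log z^{\Delta_2}=d\sum c_kw^k.
\]
For $k\ge1$ we have $\val a_k>0$ and $\val c_k\ge0$, while $a_{-k}$ and $c_{-k}$ have valuation at least $k\ell_i$. At the endpoint of the rung on $\Delta_j$, the character $z^{\Delta_j}$ reduces to a function of degree one on the line. Hence $\val a_{-1}=\ell_i$ and $\val c_1=0$.

The residue $\sum_k kc_ka_{-k}$ of $g\,d\log z^{\Delta_2}$ on this annulus therefore has valuation exactly $\ell_i$. By the residue theorem on the wide open curve $W$ \cite{Col89}, the three residues sum to zero. This is impossible, since the $\ell_i$ are distinct. By Theorem~\ref{thm:forward}, $L_V$ is obstructed for every $\rho$.
\end{proof}

\appendix
\section{Auxiliary results on analytic curves}\label{app}

The first lemma is a form of the known faithfulness of smooth tropicalizations; compare \cite{BPR16,Jel20}.

\begin{lemma}\label{lem:shape}
Let $Y$ be a realization of a smooth curve $V$, with normalization $\widetilde Y$. For each vertex $v$ there are a line $C_v$ and an isomorphism $y_v:C_v\to\widetilde Y$ over the open star of $v$. There is $a>0$ such that $\val(y_v(p)/p-1)\ge a$ over $S_v(0.7)$. The lines at the two ends of a bounded edge have the same asymptote along it.
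\end{lemma}

\begin{proof}
Over an open edge, a character of slope one maps $\widetilde Y$ finitely onto an open annulus or punctured disk. Its degree is one, so it is an isomorphism.

The part of $\widetilde Y$ over $v$ is an affinoid. Its canonical reduction $Z$ is a reduced affine curve, finite over $(\CC^*)^n$. The points at infinity of $Z$ correspond to the three adjacent annuli, and the orders of the characters at these points are given by the edge directions. These orders sum to zero on each component of $Z$. No proper nonempty subset of the directions sums to zero, so $Z$ is irreducible. The coordinate $z_1$ has one zero and one pole. Hence the normalization of $Z$ maps isomorphically onto a complex line, and therefore so does $Z$. Let $C_v$ be this line, viewed over $\Lambda$.

Filling in the three annuli with disks gives a proper curve with good reduction of genus zero. Identify it with the closure of $C_v$, placing the three punctures at the centers of the added disks. The moduli of the annuli are the edge lengths, so this identification restricts to the required $y_v$.

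Each coordinate of $y_v(p)/p$ is a unit of valuation zero, with reduction $1$ over $v$. On an annulus, such a unit is a constant times $1+h$ with $\val h>0$. Thus $\val(y_v(p)/p-1)>0$ everywhere. These bounded functions extend over the punctures of unbounded edges. The maximum principle on the resulting affinoid over $S_v(0.7)$ gives $a$. Finally, the asymptote along $e$ is determined by the reductions of the characters in $e^\perp$ on the annulus over $e$, so it is the same from both ends.
\end{proof}

The second lemma is the Schwarz lemma used in Section~\ref{sec:converse}.

\begin{lemma}\label{lem:schwarz}
Let $C$ be a line at $v$. Let $S$ be its tropicalization with some legs truncated, subdivided locally finitely into a small tripod and segments $I$. Suppose that sections $s_I\in\Gamma(C_I,N)$ satisfy $\val s_I\ge\lambda$, and $\val(s_I-s_{I'})\ge\lambda+\gamma$ over common endpoints. Then there is $t\in\Lambda^n$ with $\val t\ge\lambda$ such that
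\[
\val(s_I-[t])\ge\lambda+\gamma
\]
whenever both $I$ and $v$ are at lattice distance at least $\gamma$ from the truncated ends.
\end{lemma}

\begin{proof}
We may assume that $C=\{1+z_1+z_2=0,\ z_3=\dots=z_n=1\}$. The map
\[
[\xi]\longmapsto(z_1\xi_1+z_2\xi_2,\ \xi_3,\dots,\xi_n)
\]
identifies $N$ isometrically with $\cO(1)\oplus\cO^{n-2}$ on the closure $\PP^1$ of $C$. The global sections of this bundle are exactly the $[t]$ with $t\in\Lambda^n$. The minimal valuation of $[t]$ over $v$ is $\val t$.

First suppose that all three legs are truncated. Add the three remaining disks of $\PP^1$ as further pieces, each carrying the zero section. Consider a junction of two pieces, say on the leg where $z_1\to0$. The other legs are treated by symmetry.

Expand the difference between the inner and outer sections as a Laurent series in $z_1$, using the homogeneous coordinate $z_0$ as a frame of $\cO(1)$. The nonnegative powers extend over the disk beyond the junction, and the negative powers extend over its complement. Neither extension lowers the valuation. Moreover, the valuation of the negative part increases at least by the lattice distance travelled from the junction towards $v$, and it retains this gain on the other legs.

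Add the nonnegative part to all pieces beyond the junction, and subtract the negative part from all the others. This removes the discrepancy at this junction and changes no other discrepancy. Doing so at every junction produces a global section $[t]$, with $\val t\ge\lambda$.

The corrections from the original junctions have valuation at least $\lambda+\gamma$. Those from the three ends have valuation at least $\lambda$, and only their negative parts affect the $s_I$. These gain at least $\gamma$ on the pieces in the statement. This proves the lemma in the truncated case.

If some legs are unbounded, truncate them at distant junctions. The resulting $t$ is determined modulo $T^{\lambda+\gamma}$ by the central section over $v$. So a single $t$ works for all sufficiently distant truncations, and hence for all $I$.
\end{proof}

\end{document}
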